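\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,centering]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\e}{\mathrm{e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Torus}{{\mathbb{T}_2}}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\scalar}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
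\title[Point vortices of both signs]{Mean field limit and fluctuations for signed point vortices of generalized Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We derive the generalized SQG equations on the 2D torus from the deterministic motion of $N$ point vortices of both signs, with no regularization of the interaction. The result covers the whole range from SQG to Euler, both ends included. Every smooth solution is obtained, for as long as it stays smooth, from independent vortices sampled from a local Gibbs state. We prove a mean field limit, propagation of chaos and a central limit theorem. The circulations may have any size from $N^{-1}$ to $o(N^{-1/2})$, with a logarithmic margin for SQG. For SQG we also require that no group of vortices has zero total intensity, which holds for two species with irrational ratio.
\end{abstract}
\maketitle

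\section{Introduction}

This paper is about the passage from point vortices to the equations
\begin{equation}\label{e:sqg}
  \partial_t\theta+u\cdot\nabla\theta=0,
  \qquad u=\nabla^\perp(-\Delta)^{-\frac m2}\theta,
\end{equation}
on the two dimensional torus, for $1\le m\le2$. The two ends of this range are the Euler equations ($m=2$) and the surface quasi-geostrophic equation, or SQG ($m=1$).

Geldhauser and Romito \cite{GelRom} proved limit theorems for the vortices of \eqref{e:sqg} at equilibrium, with random intensities of arbitrary sign. For $m<2$ the Gibbs weight is not integrable, so they had to smooth the interaction. They left open the relation between the vortex \emph{dynamics} and the equation. For vortices of one sign this relation is now understood, through the modulated energy of Serfaty \cite{Ser}. With two signs and $m<2$ the energy gives no control. One pair of opposite vortices, at a distance polynomially small in $N$, can cancel the energy of the entire flow. This is the same instability that destroys the Gibbs measure. To our knowledge, no mean field limit was known for signed vortices, without noise or cut-off, for any $m<2$.

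We prove such a limit. Given a smooth solution $\theta$ on $[0,T]$, we sample the vortices independently from the law of maximal entropy that has vorticity $\theta_0$, and let them move under the singular interaction. Their empirical vorticity converges to $\theta$ on all of $[0,T]$, chaos propagates, and the fluctuations converge to the Gaussian solution of the linearized equation. For $m>1$ the distribution of the intensities is arbitrary with compact support. For SQG we need the non-neutral cluster condition familiar from the theory of finitely many vortices.

The proof does not use the energy. It follows the likelihood ratio between the true law of the vortices and the product law predicted by \eqref{e:sqg}. Along a trajectory, the logarithm of this ratio is the time integral of a quadratic form with a kernel of size $|x-y|^{m-2}$. For $m>1$ the kernel is square integrable and the ratio stays bounded in probability. For SQG we can only bound the ratio by a power of $N$. Such a bound allows clusters of vortices so tight that the quadratic form is polynomially large. It does limit the number of vortices in a cluster, and we show that a non-neutral cluster of bounded size produces a bounded amount of likelihood per unit time, however tight it is.
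\bigskip

Section~\ref{s:model} describes the model, earlier work and the initial data. Section~\ref{s:main} states the results and their limitations. The proofs are in Section~\ref{s:proofs}.

We use the following notation. The torus is $\Torus=\R^2/\mathbb{Z}^2$, with Lebesgue measure $\ell$ and distance $|x-y|$, and $H^r$ is the Sobolev space on $\Torus$. The integral of $F$ against $\mu$ is written $\mu(F)$ or $\scalar{\mu,F}$. For a function $\phi$ of time and space,
\[
  \|\phi\|_\star=\sup_t\bigl(\|\phi_t\|_{H^4}+\|\partial_t\phi_t\|_{L^\infty}\bigr).
\]
Recall that $H^4\subset C^2$. Constants $C,c$ depend only on the data $m,\theta,T,\nu,s_0$ fixed in Section~\ref{s:model}. Constants $C_k$ may also depend on an integer $k$. We write $V_N=O_\Prob(v_N)$ if the laws of $V_N/v_N$ are tight.

\section{The model}\label{s:model}

\subsection{Generalities on the model}

Smooth initial data give unique smooth solutions of \eqref{e:sqg}, locally in time \cite{CMT,CCCGW}. We fix once and for all a solution $\theta\in C^\infty([0,T]\times\Torus)$. Its average need not vanish, since constants generate no velocity.

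Let $G$ be the zero average Green function of $(-\Delta)^{m/2}$, and $K=\nabla^\perp G$. The function $G$ is even and smooth off the origin. Near the origin it differs by a smooth function from a multiple of $|x|^{m-2}$, or of $\log|x|$ if $m=2$. Hence $K$ is odd, is divergence free off the origin, and
\begin{equation}\label{e:K}
  |K(x)|\le C|x|^{m-3}\le C|x|^{-2},
  \qquad
  |K(x)\cdot x|\le C|x|\quad\text{for }|x|\le\tfrac14.
\end{equation}
As in \cite{Sch}, for a test function $\phi$ we introduce the symmetric kernel
\begin{equation}\label{e:H}
\begin{gathered}
  H_\phi(x,y)=\tfrac12K(x-y)\cdot\bigl(\nabla\phi(x)-\nabla\phi(y)\bigr),\\
  |H_\phi(x,y)|\le C\|\phi\|_{C^2}|x-y|^{m-2}.
\end{gathered}
\end{equation}
If $\vartheta$ is $\theta$ plus any constant, then
\begin{gather}
  \frac{d}{dt}\scalar{\vartheta,\phi}
    =\scalar{\vartheta,\partial_t\phi}+\iint H_\phi(x,y)\vartheta(x)\vartheta(y)\,dx\,dy,\label{e:weak}\\
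  2\int H_\phi(\cdot,y)\vartheta_t(y)\,dy
    =u_t\cdot\nabla\phi-G*(\nabla^\perp\theta_t\cdot\nabla\phi)=:\Lc_t\phi.\label{e:L}
\end{gather}
Both identities follow by splitting $H_\phi$ into its two terms, with principal values when $m=1$. The linearization of \eqref{e:sqg} at $\theta$ is $\partial_t\zeta=\Lc_t^*\zeta$, that is
\begin{equation}\label{e:lin}
  \partial_t\zeta+u\cdot\nabla\zeta+\nabla\theta\cdot\nabla^\perp G*\zeta=0.
\end{equation}
Since $m\ge1$, both $\Lc_t$ and $\Lc_t^*$ are smooth transport operators plus operators bounded on every $H^r$. The usual energy estimates show that the solution map $\zeta_0\mapsto(U_t\zeta_0)_{t\le T}$ of \eqref{e:lin} is bounded from $H^{-4}$ to $C([0,T];H^{-4})$. They also show that, for $t\le T$ and smooth $\varphi$, the backward problem $\partial_r\phi+\Lc_r\phi=0$, $\phi_t=\varphi$, has a smooth solution on $[0,t]$, with
\begin{equation}\label{e:dual}
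  \|\phi\|_\star\le C\|\varphi\|_{H^4},
  \qquad
  \scalar{U_t\zeta_0,\varphi}=\scalar{\zeta_0,\phi_0}.
\end{equation}

\subsection{The point vortex motion}

Vortices with positions $X_i$ and circulations $\eps\gamma_i$ move according to
\begin{equation}\label{e:motion}
  \dot X_i=\eps\sum_{j\ne i}\gamma_jK(X_i-X_j),\qquad i=1,\dots,N.
\end{equation}
We call $\gamma_i$ the intensity. The classical mean field scaling is $\eps\asymp N^{-1}$.

For $m=2$, convergence of signed vortices to the Euler equations was proved by Goodman, Hou and Lowengrub \cite{GHL} for data on a grid, and by Schochet \cite{Sch} in the framework of weak solutions. For vortices driven by independent noises see \cite{FHM,JabWan,FenWan}.

For $m<2$ the interaction is more singular than the Coulomb one. The modulated energy method \cite{Ser,NRS} gives the mean field limit for all $0<m<2$, for vortices of one sign. Methods that need no coercive energy have appeared recently \cite{BDJ,NguSer}. The closest result to ours is due to Bresch, Duerinckx and Jabin \cite{BDJ}. They prove propagation of chaos for \emph{identical} particles when $K$ is odd and divergence free and $|x|K$ is locally square integrable. In our setting this means $m>1$, so SQG is excluded. For $m>1$ and $\eps\asymp N^{-1}$, their duality argument can probably be adapted to the initial data introduced below, and would give convergence without our estimates.

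Gaussian fluctuations are known for diffusive systems \cite{WZZ,DGR}, and at or near equilibrium \cite{BodGui,GelRom,GroRom,DueJab}. In the scaling $\eps\asymp N^{-1/2}$, uniformly distributed vortices converge along subsequences to random solutions with white noise marginals. This was shown by Flandoli \cite{Fla} for $m=2$, and by Flandoli and Saal \cite{FlaSaa} for $1<m<2$.

\subsection{Local Gibbs states}

As in \cite{Ner,GelRom}, we fix a prior distribution $\nu$ of the intensities. It is a probability measure on $\R$ with compact support $\Sigma$, and we assume that it charges both open half lines. Put $\Mc(y)=\int\e^{\gamma y}\,\nu(d\gamma)$. Then $\Mc'$ is a smooth increasing diffeomorphism of $\R$, and $\Mc'(0)=\nu(\gamma)$.

Fix $s_0>0$ and let $s=s_N\in[s_0,\sqrt N]$. This parameter sets the size of the circulations. Define
\begin{equation}\label{e:gibbs}
\begin{gathered}
  a_t=(\Mc')^{-1}\Bigl(\nu(\gamma)+\frac{\theta_t}{s}\Bigr),
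  \qquad Z=\int\Mc(a_0)\,d\ell,\\
  f_t(\gamma,x)=\frac1Z\e^{\gamma a_t(x)},
  \qquad\eps=\frac{sZ}{N},
\end{gathered}
\end{equation}
and $\bar\theta_t(x)=\int\gamma f_t(\gamma,x)\,\nu(d\gamma)$. We call $f_t$ the \emph{local Gibbs state} of $\theta_t$.

\begin{lemma}\label{l:gibbs}
For every $t\in[0,T]$, $f_t$ is a probability density with respect to $\nu\otimes\ell$, and
\begin{equation}\label{e:mean}
  \eps N\bar\theta_t=\theta_t+s\,\nu(\gamma).
\end{equation}
Moreover $\scalar{\bar\theta_t,a_t}$ is constant in time, $\partial_ta+\Lc_ta=0$, and
\[
  C^{-1}\le Z\le C,\qquad f_t\le C,\qquad\|\eps Na\|_\star\le C.
\]
\end{lemma}
\begin{proof}
Formula \eqref{e:mean} follows from $\bar\theta_t=\Mc'(a_t)/Z$. Write $a=\Psi(\theta/s)$, with $\Psi$ smooth and $\Psi(0)=0$. Then $a$ is transported by the incompressible field $u$, so the integral of any function of $a_t$ is constant in time. Since $\nabla^\perp\theta\cdot\nabla a=0$, we have $\Lc_ta=u\cdot\nabla a$. Finally $s\Psi(\theta/s)$ and each of its derivatives are bounded uniformly in $s\ge s_0$.
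\end{proof}

Among the densities $g$ with $\int\gamma g\,d\nu=\bar\theta_t$, the state $f_t$ has maximal entropy, because $\int g\log g\ge\int g\log f_t=\int f_t\log f_t$. It is therefore the natural way of sampling a given vorticity field in the Onsager--Joyce--Montgomery theory \cite{Ons,JoyMon}.

For SQG we need one more condition on the prior. It is the condition under which Marchioro and Pulvirenti \cite[Chapter 4]{MarPul} bound the trajectories of finitely many Euler vortices.

\begin{definition}
The prior $\nu$ is \emph{non-neutral} if $\gamma_1+\dots+\gamma_n\ne0$ for all $n\ge1$ and all $\gamma_1,\dots,\gamma_n\in\Sigma$, repetitions being allowed.
\end{definition}

For example $\Sigma=\{1,-\alpha\}$ is non-neutral for every irrational $\alpha>0$. So is almost every finite set of intensities.

\section{Main results}\label{s:main}

Throughout, the pairs $(\gamma_i,X_i(0))$, $i\le N$, are independent with law $f_0\,\nu\otimes\ell$, and the positions solve \eqref{e:motion} with $\eps$ given by \eqref{e:gibbs}. Almost surely there is no collision in $[0,T]$, by Lemma~\ref{l:collision}. The empirical vorticity, with the constant in \eqref{e:mean} removed, is
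\[
  \theta^N_t=\eps\sum_{i=1}^N\gamma_i\delta_{X_i(t)}-s\,\nu(\gamma).
\]
We set
\[
  \sigma_N=\eps\sqrt N\asymp\frac{s_N}{\sqrt N},
  \qquad
  \kappa_N=\begin{cases}1&\text{if }m>1,\\ \log N&\text{if }m=1.\end{cases}
\]
The number $\sigma_N$ is the size of the sampling error at time $0$. In the classical scaling $s$ is fixed, $\sigma_N\asymp N^{-1/2}$, and all the conditions on $\sigma_N$ below hold.

\begin{theorem}[Mean field limit]\label{t:lln}
Let $1\le m\le2$. If $m=1$, assume that $\nu$ is non-neutral. Then
\[
  \sup_{t\le T}\|\theta^N_t-\theta_t\|_{H^{-4}}=O_\Prob(\sigma_N+\kappa_N\sigma_N^2).
\]
In particular, if $\kappa_N\sigma_N^2\to0$, then $\theta^N\to\theta$ in $C([0,T];H^{-4})$ in probability.
\end{theorem}

The vortices also remain asymptotically independent, even in very large groups. Let $F^{N,n}_t$ be the law of $(\gamma_i,X_i(t))_{i\le n}$.

\begin{theorem}[Propagation of chaos]\label{t:chaos}
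Under the assumptions of Theorem~\ref{t:lln}, if $n=n(N)$ satisfies $n\kappa_N/N\to0$, then
\[
  \sup_{t\le T}\bigl\|F^{N,n}_t-(f_t\,\nu\otimes\ell)^{\otimes n}\bigr\|_{\mathrm{TV}}\longrightarrow0.
\]
\end{theorem}

For the fluctuations, put $\zeta^N=(\theta^N-\theta)/\sigma_N$ and suppose that $s_N\to s_\infty\in[s_0,\infty]$. Then $f_0$ converges uniformly to a density $f^\infty_0$, which equals $1$ if $s_\infty=\infty$. Let $\zeta_0$ be the centred Gaussian field such that $\scalar{\zeta_0,\varphi}$ has the variance of $\gamma\varphi(x)$ under $f^\infty_0\,\nu\otimes\ell$.

\begin{theorem}[Central limit theorem]\label{t:clt}
Under the assumptions of Theorem~\ref{t:lln}, if $s_N\to s_\infty$ and $\kappa_N\sigma_N\to0$, then $\zeta^N$ converges in law in $C([0,T];H^{-4})$ to the solution of the linearized equation \eqref{e:lin} with initial condition $\zeta_0$.
\end{theorem}

All three theorems follow from one estimate. It involves the log-likelihood ratio
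\[
  Y_t=\sum_{i=1}^N\gamma_i\bigl(a_0(X_i(0))-a_t(X_i(t))\bigr),
\]
for which the trivial bound is $|Y_t|\le CN$.

\begin{theorem}[Quantitative estimate]\label{t:key}
Let $1\le m\le2$. There are $C,c>0$ with the following property. Suppose that either
\begin{enumerate}
  \item[(a)] $m>1$ and $2\le q\le c\log N$, or
  \item[(b)] $\nu$ is non-neutral and $q=A\log N$, with $A\ge1$ fixed.
\end{enumerate}
Let $N$ be large enough, depending on the data and in case {\rm(b)} on $A$. Then, with probability at least $1-3\e^{-q}$, we have $\sup_{t\le T}|Y_t|\le Cq$ and
\begin{equation}\label{e:key}
  \sup_{t\le T}\bigl\|\theta^N_t-\theta_t-U_t(\theta^N_0-\theta_0)\bigr\|_{H^{-4}}\le Cq\,\sigma_N^2.
\end{equation}
\end{theorem}

\begin{remark}[Large circulations and long times]
The condition $\sigma_N\to0$ is necessary for the mean field limit, already at time $0$. For $m>1$, Theorem~\ref{t:lln} therefore covers every scaling between the classical one and the white noise scaling of \cite{Fla,FlaSaa}. By comparison, for one sign and $m<2$, modulated energy estimates carry an error of order at least $\sigma_N^2N^{1-m/2}$. This error diverges in part of our range.

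After a change of time, \eqref{e:motion} is the system with circulations $\gamma_i/N$ on the interval $[0,sZT]$. Thus states at distance of order $1/s$ from the equilibrium $\nu\otimes\ell$ follow the nonlinear equation for times of order $s$. This holds for any $s=o(\sqrt{N/\kappa_N})$.
\end{remark}

\begin{remark}[Equilibria]
A smooth solution of the mean field equation $f=Z^{-1}\e^{-\beta\gamma\psi}$, with $\psi=G*\int\gamma f\,d\nu$, is a stationary local Gibbs state. It corresponds to $a=-\beta\psi$ and $s=1/Z$. The theorems apply to it for every real $\beta$, negative temperatures included, although for $m<2$ and $\beta\neq0$ there is no Gibbs measure behind it.
\end{remark}

\begin{remark}[Other initial laws]
In case (b), let the initial law have density at most $N^{A'}$ with respect to the product law. Then \eqref{e:key} still holds, with probability at least $1-3N^{A'-A}$. For finite $\Sigma$, this allows one to prescribe the number of vortices of each species within $O(\sqrt N)$ of its mean.

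It also covers, with $\theta=0$, the regularized Gibbs measures of \cite{GelRom} with $\beta>0$. Indeed their density is at most the exponential of a constant times the regularized self-energy, which is assumed there to be $O(\log N)$. For non-neutral $\nu$ and $1\le m<2$, the Gaussian fluctuations found in \cite{GelRom} are therefore left unchanged by the \emph{singular} dynamics, with circulations $\gamma_i/N$, up to times $o(\sqrt N/\log N)$.
\end{remark}

\begin{remark}[What is not proved]
Three cases remain open. For $m<1$ the natural size of $Y_t$ in our argument is a power of $N$, which no longer bounds the size of clusters. For SQG with intensities $\pm1$, tight dipoles travel at high speed and Lemma~\ref{l:confine} fails. For a general density $f(\gamma,x)$ in place of \eqref{e:gibbs}, the kernel that drives the likelihood has the stronger singularity $|x-y|^{m-3}$.
\end{remark}

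\section{Proofs of the main results}\label{s:proofs}

We write $\omega_t=(\gamma_i,X_i(t))_{i\le N}$ for the configuration at time $t$, and $d_{ij}=|X_i-X_j|$. Let $P_t=(f_t\,\nu\otimes\ell)^{\otimes N}$. Thus $\omega_0$ has law $P_0$, and under each $P_t$ the positions are independent with density at most $C$. For a configuration with distinct positions put
\begin{gather*}
  \xi_t=\sum_i\gamma_i\delta_{X_i}-N\bar\theta_t,
  \qquad
  Q_t[\phi]=\frac1N\iint_{x\ne y}H_\phi(x,y)\,\xi_t(dx)\,\xi_t(dy),\\
  Q^\rho[\phi]=\frac1N\sum_{i\ne j:\ d_{ij}\le\rho}\gamma_i\gamma_jH_\phi(X_i,X_j).
\end{gather*}
Inside time integrals these quantities are evaluated at the current configuration. By \eqref{e:mean}, $\theta^N_t-\theta_t=\eps\xi_t$. We start with four lemmas that hold for every prior.

\begin{lemma}\label{l:identity}
As long as there is no collision, for every smooth $\phi$,
\begin{equation}\label{e:identity}
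  \frac{d}{dt}\scalar{\xi_t,\phi_t}=\scalar{\xi_t,\partial_t\phi_t+\Lc_t\phi_t}+\eps N\,Q_t[\phi_t].
\end{equation}
In particular $Y_t=-\int_0^tQ_r[\eps Na_r]\,dr$.
\end{lemma}
\begin{proof}
Since $K$ is odd,
\[
  \frac{d}{dt}\sum_i\gamma_i\phi(X_i)=\sum_i\gamma_i\partial_t\phi(X_i)+\eps\sum_{i\ne j}\gamma_i\gamma_jH_\phi(X_i,X_j).
\]
Subtract \eqref{e:weak} for $\vartheta=\eps N\bar\theta$, divided by $\eps$. Then expand the double sum using $\sum_i\gamma_i\delta_{X_i}=\xi+N\bar\theta$. By \eqref{e:L} the cross term is $\scalar{\xi,\Lc_t\phi}$, which gives \eqref{e:identity}. For the last claim take $\phi=a$ and use Lemma~\ref{l:gibbs}.
\end{proof}

The next lemma is a pathwise substitute for the entropy inequality in the relative entropy method of Yau \cite{Yau} and of Jabin and Wang \cite{JabWan}. We need it because under $P_t$ the form $Q_t$ has in general no exponential moments.

\begin{lemma}\label{l:change}
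Let $E$ be an event on which there is no collision in $[0,t]$ and $Y_t\le M$. Then for every measurable $F\ge0$,
\[
  \E[\uno_EF(\omega_t)]\le\e^MP_t(F).
\]
\end{lemma}
\begin{proof}
For fixed intensities, the vector field in \eqref{e:motion} is smooth and divergence free off the diagonals. So the map $\omega_0\mapsto\omega_t$ is injective on its domain and preserves $(\nu\otimes\ell)^{\otimes N}$. The density of $P_0$ at $\omega_0$ is $\e^{Y_t}$ times the density of $P_t$ at $\omega_t$. The claim follows by changing variables.
\end{proof}

For $0<\delta<\frac18$, let $T_\delta$ be the first time in $[0,T]$ at which $\min_{i\ne j}d_{ij}\le\delta$. Here and below, a first time is $+\infty$ if there is none. The following is a quantitative form of an argument of D\"urr and Pulvirenti \cite{DurPul}.

\begin{lemma}\label{l:collision}
Let $M\ge0$, and let $\tau\le T\wedge T_\delta$ be a random time such that $Y_t\le M$ for $t<\tau$. Then
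\[
  \Prob[\tau=T_\delta]\le C\e^MN^3\delta\log(1/\delta).
\]
In particular, almost surely there is no collision in $[0,T]$.
\end{lemma}
\begin{proof}
Take a smooth $\chi\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $V=\sum_{i<j}\chi(d_{ij}/\delta)$. By the second bound in \eqref{e:K}, the mutual interaction of $i$ and $j$ contributes at most $C\eps$ to $|\dot d_{ij}|$. Hence for $t<\tau$,
\[
  |\dot V|\le\frac{C\eps}{\delta}\sum_{i\ne j}\uno_{\{d_{ij}\le2\delta\}}
  \Bigl(1+\sum_{l\ne i,j}d_{il}^{-2}\uno_{\{d_{il}>\delta\}}\Bigr).
\]
Since $\eps\le C$, the right-hand side has mean at most $CN^3\delta\log(1/\delta)$ under $P_t$. Also $P_0(V)\le CN^2\delta^2$. On $\{\tau=T_\delta\}$ we have $1\le V(0)+\int_0^\tau|\dot V|\,dt$, so the estimate follows from Lemma~\ref{l:change}. For the last claim take $\tau=T\wedge T_\delta$ and $M=CN$, and let $\delta\to0$ with $N$ fixed.
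\end{proof}

We now estimate what is left of $Q_t$ when the closest pairs are removed. We use an inequality of Gin\'e, Lata\l a and Zinn \cite[Theorem 3.3 and Corollary 3.4]{GLZ}, in its moment form. Let $z_1,\dots,z_N$ be independent with law $\pi$. Let $g$ be a bounded symmetric kernel with $\int g(z,z')\,\pi(dz')=0$ for all $z$. Then for $q\ge2$, up to a universal factor, $\|\sum_{i\ne j}g(z_i,z_j)\|_{L^q}$ is at most
\begin{equation}\label{e:glz}
  q^{\frac12}N\|g\|_{L^2(\pi\otimes\pi)}+qN\|g\|_{\mathrm{op}}
  +q^{\frac32}N^{\frac12}\sup_z\|g(z,\cdot)\|_{L^2(\pi)}+q^2\|g\|_\infty.
\end{equation}
Here $\|g\|_{\mathrm{op}}$ is the norm of the integral operator with kernel $g$ on $L^2(\pi)$.

\begin{lemma}\label{l:far}
Let $\max(2,\kappa_N)\le q\le\sqrt N$ and
\[
  \Rc_{t,q}=\sup_{\|\phi\|_{H^4}\le1}\bigl|Q_t[\phi]-Q^{q/N}[\phi]\bigr|.
\]
Then $\|\Rc_{t,q}\|_{L^q(P_t)}\le Cq$ for all $t\le T$.
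\end{lemma}
\begin{proof}
First fix $\phi$ with $\|\phi\|_{C^2}\le1$. Put $\rho=q/N$ and $h=H_\phi\uno_{\{|x-y|>\rho\}}$. The kernel $H_\phi-h$ contributes to $Q_t[\phi]$ the sum $Q^\rho[\phi]$, together with two terms involving $\bar\theta_t$. By \eqref{e:H} these two terms are at most $CN\rho^m\le Cq$.

To treat $h$, put $h_1(x)=\int h(x,y)\bar\theta_t(y)\,dy$ and $h_0=\scalar{\bar\theta_t,h_1}$. Both are bounded by $C$. For $z=(\gamma,x)$ and $z'=(\gamma',x')$ define
\[
  \tilde h(z,z')=\gamma\gamma'h(x,x')-\gamma h_1(x)-\gamma'h_1(x')+h_0.
\]
This kernel has mean zero in each variable under $\pi=f_t\,\nu\otimes\ell$, and with $z_i=(\gamma_i,X_i)$,
\[
  \frac1N\iint h\,d\xi_t\,d\xi_t
  =\frac1N\sum_{i\ne j}\tilde h(z_i,z_j)-\frac2N\sum_i\gamma_ih_1(X_i)+h_0.
\]
The last two terms are bounded by $C$. From \eqref{e:H} and $N^{-1}\le\rho\le1$ we get
\[
  \sup_z\|\tilde h(z,\cdot)\|_{L^2(\pi)}^2\le C\kappa_N,
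  \qquad\|\tilde h\|_{\mathrm{op}}\le C,
  \qquad\|\tilde h\|_\infty\le C/\rho,
\]
the second bound by Schur's test. Applying \eqref{e:glz} to $g=\tilde h/N$ gives
\[
  \bigl\|Q_t[\phi]-Q^\rho[\phi]\bigr\|_{L^q(P_t)}
  \le C\Bigl(\sqrt{q\kappa_N}+q+q^{\frac32}\sqrt{\kappa_N/N}+\frac{q^2}{N\rho}\Bigr)\le Cq.
\]

Now let $(e_n)$ be the real trigonometric eigenfunctions of $-\Delta$ with positive eigenvalues $\lambda_n\asymp n$, so that $\|e_n\|_{C^2}\le C\lambda_n$. The map $\phi\mapsto Q_t[\phi]-Q^\rho[\phi]$ is linear, is continuous on $H^4$ and vanishes on constants. By Minkowski's inequality in $L^{q/2}$,
\[
  \|\Rc_{t,q}\|_{L^q(P_t)}^2
  \le C\sum_n\lambda_n^{-4}\bigl\|Q_t[e_n]-Q^\rho[e_n]\bigr\|_{L^q(P_t)}^2
  \le Cq^2\sum_n\lambda_n^{-2}\le Cq^2.\qedhere
\]
\end{proof}

\subsection{Clusters of vortices}\label{s:clusters}

This subsection is needed only in case (b), so we assume that $\nu$ is non-neutral. Fix an integer $k\ge2$. By compactness of $\Sigma$,
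\[
  \eta_k=\min\{|\gamma_1+\dots+\gamma_n|:1\le n\le k,\ \gamma_i\in\Sigma\}>0.
\]
Put
\[
  R=N^{-3/4},\qquad w=(\eps N^3)^{-1}.
\]
We call a configuration \emph{sparse} if every closed ball of radius $R$ contains at most $k$ vortices. In this subsection $N$ is large depending on $k$, and solutions are free of collisions.

In a sparse configuration there are at most $Ck4^n$ vortices within distance $2^nR$ of a given one, for each $n\ge0$. Summing over dyadic annuli, we find for every $i$
\begin{equation}\label{e:outer}
  \sum_{j:\ d_{ij}\ge1/N}|\gamma_jK(X_i-X_j)|\le Ck\,(N^2+R^{-2}\log N)\le bN^2,
\end{equation}
with $b=Ck$. Pairs closer than $1/N$ may produce arbitrarily large velocities. The next lemma shows that they cannot produce large displacements. It is a local version of the bound in \cite[Chapter 4]{MarPul}, which was extended to SQG in \cite{God}.

\begin{lemma}\label{l:confine}
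There is $D>0$, depending only on $k$ and the data, with the following property. Let $I$ be a compact interval of length at most $w$ on which the solution is sparse. Then $\{1,\dots,N\}$ can be partitioned into clusters of at most $k$ elements such that, at all times in $I$, each cluster has diameter at most $D/N$, and vortices of different clusters are at distance larger than $k/N$.
\end{lemma}
\begin{proof}
Say that a set $S$ of indices is \emph{isolated} on an interval $I'\subset I$ if $d_{ij}\ge1/N$ on $I'$ for all $i\in S$ and $j\notin S$. We claim that there are $D_1\le\dots\le D_k$, independent of $N$, with the following property. If $S$ is isolated on $I'$ and $|S|\le n$, then $|X_i(t)-X_i(t')|\le D_n/N$ for all $i\in S$ and $t,t'\in I'$.

For $n=1$, \eqref{e:outer} bounds the speed by $\eps bN^2$, and we can take $D_1=b$. Let $2\le|S|=n\le k$ and $\lambda=2D_{n-1}+2$. There are two cases.

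Suppose that at some time $t_0\in I'$ the set $S$ splits into two non-empty parts at distance at least $\lambda/N$. Let $I''$ be the largest subinterval of $I'$ containing $t_0$ on which their distance is at least $1/N$. Both parts are isolated on $I''$. By induction, their distance is at least $2/N$ on $I''$. By continuity $I''=I'$, and the claim holds with the constant $D_{n-1}$.

Otherwise $S$ has diameter at most $n\lambda/N$ throughout $I'$. Lift its vortices continuously to nearby points of $\R^2$, and consider the centre of vorticity
\begin{equation}\label{e:centre}
  B_S=\Gamma_S^{-1}\sum_{i\in S}\gamma_iX_i,\qquad\Gamma_S=\sum_{i\in S}\gamma_i.
\end{equation}
Let $\bar\gamma=\max_\Sigma|\gamma|$. Since $|\Gamma_S|\ge\eta_k$, every vortex of $S$ is within $n^2\bar\gamma\lambda/(\eta_kN)$ of $B_S$. The interactions inside $S$ cancel in $\dot B_S$, because $K$ is odd. So \eqref{e:outer} gives $|\dot B_S|\le n\bar\gamma\eps bN^2/\eta_k$. The claim follows with
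\[
  D_n=\max\bigl(D_{n-1},\,(2n^2\lambda+nb)\bar\gamma/\eta_k\bigr).
\]

Now put $\Lambda=2D_k+k+1$. Join $i$ and $j$ if $d_{ij}\le\Lambda/N$ at the left endpoint of $I$, and take as clusters the connected components of this graph. A connected set of $k+1$ vortices would lie in a ball of radius $k\Lambda/N\le R$. Hence each cluster has at most $k$ elements. As long as all clusters are isolated, the claim shows that no vortex moves by more than $D_k/N$, so different clusters stay more than $(k+1)/N$ apart. By continuity this remains true on all of $I$. We can take $D=k\Lambda+2D_k$.
\end{proof}

With this constant $D$, define
\[
  \Nc=\#\{i:\ d_{ij}\le D/N\text{ for some }j<i\}.
\]
The next lemma is the main step for SQG. Its right-hand side does not depend on how close the vortices come to each other.

\begin{lemma}\label{l:tight}
There is a constant $L_k$, depending only on $k$ and the data, such that if the solution is sparse on $[0,t]$, then for every smooth $\phi$,
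\[
  \Bigl|\int_0^tQ^{k/N}[\phi_r]\,dr\Bigr|\le L_k\|\phi\|_\star\Bigl(\int_0^t\Nc(\omega_r)\,dr+\frac1N\Bigr).
\]
\end{lemma}
\begin{proof}
Assume $\|\phi\|_\star\le1$. Let $I\subset[0,t]$ be a compact interval of length at most $w$, and take the partition of Lemma~\ref{l:confine}. Let $n_I$ be the number of clusters with at least two elements. The largest index of each such cluster is counted by $\Nc$, so $n_I\le\Nc(\omega_r)$ for every $r\in I$. For such a cluster $S$ put
\[
  Q_S=\frac1N\sum_{i,j\in S,\ i\ne j}\gamma_i\gamma_jH_\phi(X_i,X_j).
\]
Every pair with $d_{ij}\le k/N$ lies inside a cluster. By \eqref{e:H}, a pair with $d_{ij}>k/N$ contributes at most $C$ to $Q_S$. Therefore, on $I$,
\begin{equation}\label{e:QS}
  \Bigl|Q^{k/N}[\phi]-\sum_SQ_S\Bigr|\le C_kn_I.
\end{equation}

We show that $Q_S$ is a time derivative, up to a bounded error. With $B_S$ as in \eqref{e:centre}, put
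\[
  W_S=\sum_{i\in S}\gamma_i\bigl(\phi(X_i)-\phi(B_S)\bigr).
\]
We have $|X_i-B_S|\le C_k/N$ and $\sum_{i\in S}\gamma_i(X_i-B_S)=0$. The linear term in Taylor's formula therefore cancels, and $|W_S|\le C_kN^{-2}=C_k\eps Nw$.

Let $v_i=\eps\sum_{j\notin S}\gamma_jK(X_i-X_j)$. Then $|v_i|\le\eps bN^2$ by \eqref{e:outer}, and $\Gamma_S\dot B_S=\sum_{i\in S}\gamma_iv_i$. Differentiating,
\begin{align*}
  \dot W_S=\eps NQ_S&+\sum_{i\in S}\gamma_i\bigl(\nabla\phi(X_i)-\nabla\phi(B_S)\bigr)\cdot v_i\\
  &+\sum_{i\in S}\gamma_i\bigl(\partial_t\phi(X_i)-\partial_t\phi(B_S)\bigr).
\end{align*}
The first sum is at most $C_k\eps N$ in absolute value. The second is at most $C_k$, hence also at most $C_k\eps N$, since $\eps N\ge c$. Integrate over $I$ and divide by $\eps N$. This gives $|\int_IQ_S\,dr|\le C_kw$. Together with \eqref{e:QS},
\[
  \Bigl|\int_IQ^{k/N}[\phi_r]\,dr\Bigr|\le C_kn_Iw.
\]
Finally cut $[0,t]$ into intervals of length $w$ and at most one shorter interval. For the former, $n_Iw\le\int_I\Nc(\omega_r)\,dr$. For the latter, $n_Iw\le Nw\le C/N$.
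\end{proof}

It remains to deal with the pairs at distance between $k/N$ and $q/N$, and to estimate $\Nc$. Put
\[
  J_i=\frac1N\sum_{j<i}d_{ij}^{-1}\uno_{\{k/N<d_{ij}\le q/N\}},
  \qquad\Jc_q=\sum_i\min(1,J_i).
\]
If the configuration is sparse and $k\le q\le N^{1/4}$, then $J_i$ has at most $k$ non-zero terms, each at most $1/k$. So $J_i\le1$, and by \eqref{e:H},
\begin{equation}\label{e:middle}
  \bigl|Q^{q/N}[\phi]-Q^{k/N}[\phi]\bigr|\le C_1\|\phi\|_{H^4}\,\Jc_q,
\end{equation}
with $C_1$ independent of $k$. It is essential that the constants in the next lemma do not depend on $k$ either.

\begin{lemma}\label{l:count}
For $N$ large depending on $k$, for $q\ge\log N$ and for $t\le T$,
\[
  \|\Jc_q\|_{L^q(P_t)}\le Cq,\qquad\|L_k\Nc\|_{L^q(P_t)}\le2q.
\]
\end{lemma}
\begin{proof}
For $F\ge0$, the inequality $y^q\le q^q\e^y$ gives $\|F\|_{L^q}\le q\,(\E\,\e^F)^{1/q}$. We reveal the vortices one at a time under $P_t$.

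Given the first $i-1$ vortices, $J_i$ has mean at most $C\int_{|y|\le q/N}|y|^{-1}dy\le Cq/N$. Since $\e^y\le1+2y$ on $[0,1]$, we get $P_t(\e^{\Jc_q})\le(1+Cq/N)^N\le\e^{Cq}$. This proves the first bound.

Given the first $i-1$ vortices, the index $i$ is counted by $\Nc$ with probability at most $CD^2/N$. Hence $P_t(\e^{L_k\Nc})\le\exp(CD^2\e^{L_k})$. The right-hand side does not depend on $N$, so it is at most $2^q$ for $N$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{t:key}}

For an exponent $q'$ define
\[
  \Wc_{t,q'}=\Rc_{t,q'}\ \text{ in case (a)},\qquad
  \Wc_{t,q'}=\Rc_{t,q'}+C_1\Jc_{q'}+L_k\Nc\ \text{ in case (b)},
\]
where $k$ will be chosen below. By Lemmas~\ref{l:far} and~\ref{l:count} there is $C_\star$, \emph{independent of $k$}, such that for $N$ large
\begin{equation}\label{e:W}
  \|\Wc_{t,q'}\|_{L^{q'}(P_t)}\le C_\star q'.
\end{equation}
This holds for $2\le q'\le\log^2N$ in case (a), and for $\log N\le q'\le\log^2N$ in case (b).

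\medskip\noindent\emph{Step 1: choice of the constants.}
By Lemma~\ref{l:gibbs} there is $\Theta\ge1$, depending only on the data, such that $\|\eps Na\|_\star\le\Theta$. Fix an integer $p\ge1$ with
\begin{equation}\label{e:p}
  \e^2C_\star\Theta\,T/p\le\tfrac14.
\end{equation}
For $j=1,\dots,p$ let $I_j=[(j-1)T/p,jT/p)$ and $q_j=2^jq$, and put $q(t)=q_j$ for $t\in I_j$. For $N$ large, \eqref{e:W} applies to every $q_j$. Let $T_Y$ be the infimum of the times $t\in[0,T)$ at which $Y_t>q(t)$.

In case (a) we take $c=(m-1)2^{-p-2}$ and $\tau=T\wedge T_Y$. In case (b) we put
\[
  B=2^pA,\qquad L=A+B+4,\qquad\delta=N^{-L},\qquad k=\lceil6L\rceil,
\]
so that $\e^{q_p}=N^B$. We let $T_{\mathrm{cr}}$ be the first time in $[0,T]$ at which the configuration is not sparse, and we take
\[
  \tau=T\wedge T_Y\wedge T_\delta\wedge T_{\mathrm{cr}}.
\]
In both cases Lemma~\ref{l:change} gives, for $t\in[0,T)$ and $F\ge0$,
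\begin{equation}\label{e:dom}
  \E[\uno_{\{t<\tau\}}F(\omega_t)]\le\e^{q(t)}P_t(F).
\end{equation}

\medskip\noindent\emph{Step 2: a pathwise bound.}
For every $t\le\tau$ and every smooth $\phi$ on $[0,t]\times\Torus$,
\begin{equation}\label{e:path}
  \Bigl|\int_0^tQ_r[\phi_r]\,dr\Bigr|
  \le\|\phi\|_\star\Bigl(\int_0^t\Wc_{r,q(r)}(\omega_r)\,dr+\Ec\Bigr).
\end{equation}
In case (a) this follows from the definition of $\Rc$ and from \eqref{e:H}, with
\[
  \Ec=\frac CN\int_0^\tau\sum_{i\ne j}d_{ij}^{m-2}\uno_{\{d_{ij}\le q_p/N\}}\,dr.
\]
In case (b) it holds with $\Ec=L_k/N$. Indeed, write
\[
  Q_r=\bigl(Q_r-Q^{q(r)/N}\bigr)+\bigl(Q^{q(r)/N}-Q^{k/N}\bigr)+Q^{k/N}.
\]
For $t<\tau$ the solution is sparse on $[0,t]$, and the three terms are bounded by the definition of $\Rc$, by \eqref{e:middle} and by Lemma~\ref{l:tight}. The case $t=\tau$ follows by letting $t\uparrow\tau$.

\medskip\noindent\emph{Step 3: the exceptional events.}
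For $r\in I_j$, \eqref{e:dom} and \eqref{e:W} give
\[
  \bigl\|\uno_{\{r<\tau\}}\Wc_{r,q_j}(\omega_r)\bigr\|_{L^{q_j}(\Prob)}\le\e\,C_\star q_j.
\]
By the inequalities of Minkowski and Markov, and by \eqref{e:p}, the bound
\begin{equation}\label{e:good}
  \int_{I_j}\uno_{\{r<\tau\}}\Wc_{r,q_j}(\omega_r)\,dr\le\e^2C_\star q_j\frac Tp\le\frac{q_j}{4\Theta}
\end{equation}
fails with probability at most $\e^{-q_j}$. So it holds for all $j$, outside an event of probability at most $\sum_j\e^{-q_j}\le\e^{-q}$.

In case (a), \eqref{e:dom} gives $\E[\Ec]\le C\e^{q_p}q_p^mN^{1-m}$. By the choice of $c$ we have $\e^{q_p+q}\le N^{(m-1)/2}$. Hence $\Prob[\Ec>1/\Theta]\le\e^{-q}$ for $N$ large.

In case (b), $\Ec\le1/\Theta$ for $N$ large, and we must rule out $\tau=T_\delta$ and $\tau=T_{\mathrm{cr}}$. By Lemma~\ref{l:collision}, for $N$ large,
\[
  \Prob[\tau=T_\delta]\le CN^{B+3}\delta\log(1/\delta)\le N^{-A}.
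\]
Let $\mathcal C$ be the set of configurations having $k+1$ vortices in some closed ball of radius $2R$. Then
\[
  P_t(\mathcal C)\le N^{k+1}(CR^2)^k\le C_kN^{1-k/2}.
\]
Before $T_\delta$ all speeds are at most $CN\delta^{-2}$. Put $t_1=\delta^2N^{-2}$. For $N$ large, before $T_\delta$ no vortex moves by more than $R$ in a time $t_1$. So if $\tau=T_{\mathrm{cr}}$, then either $\omega_0\in\mathcal C$, or $\tau\ge t_1$ and $\omega_r\in\mathcal C$ for all $r\in[\tau-t_1,\tau]$. By \eqref{e:dom} and $k\ge6L$, for $N$ large,
\begin{align*}
  \Prob[\tau=T_{\mathrm{cr}}]
  &\le P_0(\mathcal C)+\frac{N^B}{t_1}\int_0^TP_r(\mathcal C)\,dr\\
  &\le C_kN^{B+2L+3-k/2}\le C_kN^{-A-1}\le N^{-A}.
\end{align*}

\medskip\noindent\emph{Step 4: conclusion.}
We have found an event of probability at least $1-3\e^{-q}$ on which \eqref{e:good} holds for all $j$, $\Ec\le1/\Theta$, and $\tau=T\wedge T_Y$. We work on this event. Since $\sum_{i\le j}q_i\le2q_j$, the bound \eqref{e:path} gives
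\begin{equation}\label{e:final}
  \Bigl|\int_0^tQ_r[\phi_r]\,dr\Bigr|\le\frac{\|\phi\|_\star}{\Theta}\Bigl(\frac{q_j}2+1\Bigr)
  \qquad\text{for }t\le\tau\wedge\frac{jT}p.
\end{equation}
Take $\phi=\eps Na$. By Lemma~\ref{l:identity}, $|Y_t|\le q_j/2+1<q_j$ for these $t$, because $q_j\ge4$. If we had $T_Y<T$, then $\tau=T_Y$ would lie in some $I_j$, and continuity of $Y$ would give $Y_\tau\ge q_j$. This is a contradiction. Hence $\tau=T$ and $\sup_{t\le T}|Y_t|\le2^pq$.

Finally, let $t\le T$, let $\varphi$ be smooth, and let $\phi$ solve the backward problem with $\phi_t=\varphi$. By \eqref{e:identity}, \eqref{e:dual} and \eqref{e:final},
\[
  |\scalar{\xi_t-U_t\xi_0,\varphi}|=\eps N\Bigl|\int_0^tQ_r[\phi_r]\,dr\Bigr|\le C\eps Nq\,\|\varphi\|_{H^4}.
\]
The event on which this holds does not depend on $t$ or $\varphi$. Multiplying by $\eps$, and recalling that $\eps^2N=\sigma_N^2$, we obtain \eqref{e:key}.\qed

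\subsection{Propagation of chaos}

We prove Theorem~\ref{t:chaos}. If $m>1$, fix $q\ge2$. If $m=1$, take $q=\log N$. By Theorem~\ref{t:key}, the event $E=\{Y_t\le Cq\}$ has probability at least $1-3\e^{-q}\ge\frac12$ for $N$ large. It is invariant under permutations of the vortices.

By Lemma~\ref{l:change}, the law of $\omega_t$ conditioned on $E$ has density at most $2\e^{Cq}$ with respect to $P_t$. Its relative entropy is thus at most $Cq+\log2$. This law is exchangeable and $P_t$ is a product measure. By superadditivity of the relative entropy, its marginal on $n$ vortices has relative entropy at most $(Cq+\log2)/\lfloor N/n\rfloor$. Pinsker's inequality gives
\[
  \sup_{t\le T}\bigl\|F^{N,n}_t-(f_t\,\nu\otimes\ell)^{\otimes n}\bigr\|_{\mathrm{TV}}\le C\e^{-q}+C\sqrt{nq/N}.
\]
If $m=1$ the right-hand side tends to $0$. If $m>1$, let first $N\to\infty$ and then $q\to\infty$.\qed

\subsection{Mean field limit and central limit theorem}

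We apply Theorem~\ref{t:key}, with $q$ large but fixed if $m>1$, and with $q=\log N$ if $m=1$. It gives
\begin{equation}\label{e:close}
  \sup_{t\le T}\|\zeta^N_t-U_t\zeta^N_0\|_{H^{-4}}=O_\Prob(\kappa_N\sigma_N).
\end{equation}
The initial field
\[
  \zeta^N_0=N^{-\frac12}\sum_{i=1}^N\bigl(\gamma_i\delta_{X_i(0)}-\bar\theta_0\bigr)
\]
is a normalized sum of independent centred variables, uniformly bounded in $H^{-2}$. Hence $\E\|\zeta^N_0\|_{H^{-2}}^2\le C$. Since the maps $U_t$ are uniformly bounded on $H^{-4}$, \eqref{e:close} gives $\sup_t\|\zeta^N_t\|_{H^{-4}}=O_\Prob(1+\kappa_N\sigma_N)$. This is Theorem~\ref{t:lln}.

The embedding $H^{-2}\subset H^{-4}$ is compact, so the laws of $\zeta^N_0$ are tight in $H^{-4}$. If $s_N\to s_\infty$, Lindeberg's theorem shows that $\scalar{\zeta^N_0,\varphi}$ converges in law to $\scalar{\zeta_0,\varphi}$ for every smooth $\varphi$. Thus $\zeta^N_0\to\zeta_0$ in law in $H^{-4}$. By continuity of the solution map of \eqref{e:lin}, $(U_t\zeta^N_0)_{t\le T}$ converges in law to $(U_t\zeta_0)_{t\le T}$ in $C([0,T];H^{-4})$. When $\kappa_N\sigma_N\to0$, Theorem~\ref{t:clt} follows from \eqref{e:close}.\qed

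\end{document}
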